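\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\affg}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Orb}{\mathbb O}
\newcommand{\W}{\mathcal W}
\newcommand{\Adm}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Pol}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\Cx}{\mathscr C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bI}{\mathbf I}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem*{MainTheorem}{Main Theorem}
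\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Modular data of the exceptional $\W$-algebras]{Simple modules, characters and modular data of all exceptional $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simple modules of every exceptional $\W$-algebra $\W_k(\g,f)$, prove a formula of Weyl--Kac type for their characters, and determine the modular $S$-matrix in terms of the Springer representation of $f$. There is no restriction on the simple Lie algebra, the admissible level or the component group. We also show that $\W_k(\g,f)$ is always the Drinfeld--Sokolov reduction of the simple affine vertex algebra.
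\end{abstract}

\maketitle

\section{Introduction}

To a simple Lie algebra $\g$, a nilpotent element $f$ and a level $k$, the quantized Drinfeld--Sokolov reduction $H^0_f$ attaches a vertex algebra $\W^k=\W^k(\g,f)$ \cite{KRW}, with simple quotient $\W_k=\W_k(\g,f)$. Suppose that $k=-h^\vee+p/q$ is admissible. The associated variety of the simple affine vertex algebra $L_k(\g)$ is then the closure of a nilpotent orbit $\Orb_q$, and $\W_k$ is lisse for $f\in\Orb_q$ \cite{Ara15a}. These are the \emph{exceptional} $\W$-algebras.

Their rationality was conjectured in \cite{KW08,Ara15a}. Fasquel \cite{Fas} proved it for the subregular orbit of $\mathfrak{sp}_4$. She also classified the simple modules, computed their characters, and found that the component group permutes them nontrivially. Other cases were treated in \cite{Ara15b,AvE,CL}, and McRae \cite{McR} then proved rationality in general, by an argument that does not describe the modules.

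The representation theory has been worked out only for special families. For the principal orbit see \cite{FKW,Ara15b,AvE19}. Arakawa and van Ekeren \cite{AvE} computed the Zhu algebra of $H^0_f(L_k(\g))$ in all cases. They realized all simple modules as reductions of highest weight modules under an integrability hypothesis, which covers type $A$ and the simply laced subregular orbits and forces the component group to act trivially. The subregular orbit in type $B$ is treated in \cite{FN}, and further modular data are obtained in \cite{ABvEY}. For boundary levels and $f$ of Levi type, \cite{SXY} relates the modules to affine Springer fibres, assuming a conjectural classification.

In this article we treat all exceptional $\W$-algebras. Two obstacles have to be overcome. The reduction of highest weight modules is not known to produce all simple modules. Moreover, modules in one orbit of the component group have the same graded dimension, so graded dimensions cannot determine the $S$-matrix.

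We use the Dynkin conformal vector, and \emph{module} means Ramond twisted positive energy module. For even $f$ these are the ordinary modules, and in general the two notions correspond by spectral flow. For a simple module $\bL(E)$ with top component $E$, put $Z_E(u,\tau)=\tr_{\bL(E)}u_0\,e^{2\pi i\tau(L_0-c/24)}$. The $S$-matrix is defined by
\begin{equation}\label{eq:Zhu}
Z_E(u,-1/\tau)=\tau^n\sum_{E'}S_{E,E'}Z_{E'}(u,\tau)
\end{equation}
for $u$ of weight $n\in\Z$ with respect to Zhu's grading $L_{[0]}$ \cite{Zhu}.

Let $W$ be the Weyl group, with sign character $\epsilon$. Let $P,Q,P^\vee,Q^\vee\subset\h^*$ be the weight, root, coweight and coroot lattices, long roots having squared length $2$. For $\mu\in\h^*$, let $\Delta_\mu$ be its integral root system, $W_\mu$ its integral Weyl group, and $\Pi_\mu(\xi)=\prod_{\alpha\in\Delta_\mu^+}(\alpha|\xi)$. Put
\[
\kappa=p/q,\qquad \Gamma=Q\cap\kappa Q^\vee,\qquad D=(P+\kappa P^\vee)/\Gamma .
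\]
Let $\B_f$ be the Springer fibre of $f$ and $d$ its dimension. The Springer representation $H_{2d}(\B_f,\R)$ of $W$ carries an invariant inner product $\langle\ ,\ \rangle$, namely $(-1)^d$ times the intersection form in the resolved Slodowy slice.

Let $Pr^k$ be the set of (co)principal admissible weights. Let $\Adm$ be a set of representatives, up to $W$-conjugacy, of the weights $\mu\in Pr^k+\rho$ with $|\Delta_\mu^+|=d$. Write each of them as $\mu=\nu-\kappa\beta$ with $\nu\in P$ and $\beta\in P^\vee$. Finally, let $X_\mu$ be the set of simple modules of the finite $\W$-algebra that lie over the maximal ideal of $U(\g)$ with central character $\mu$.

\begin{MainTheorem}
Let $\g$ be any simple Lie algebra, $k=-h^\vee+p/q$ any admissible level, and $f\in\Orb_q$.

{\upshape(a)} We have $\W_k(\g,f)=H^0_f(L_k(\g))$. Its simple modules are the $\bL(E)$ with $E\in\bigsqcup_{\mu\in\Adm}X_\mu$. Each $X_\mu$ is one orbit of the component group, and $|X_\mu|$ is the multiplicity of the sign character of $W_\mu$ in $H_{2d}(\B_f,\R)$.

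{\upshape(b)} For $E\in X_\mu$,
\[
Z_E(|0\rangle,\tau)=\frac{\dim E}{|W_\mu|\,\Pi_\mu(\mu)\,\eta(\tau)^{\dim\g^f}}
\sum_{w\in W}\epsilon(w)\sum_{\xi\in w\nu-\kappa\beta+\Gamma}\Pi_\mu(\xi)\,e^{\pi i\tau|\xi|^2/\kappa}.
\]

{\upshape(c)} To each $E\in X_\mu$ is attached a vector $t_E\in H_{2d}(\B_f,\R)$ of squared length $|W_\mu|$. For fixed $\mu$ these vectors form an orthogonal basis of the subspace on which $W_\mu$ acts by the sign. For $E\in X_\mu$ and $E'\in X_{\mu'}$,
\begin{multline*}
S_{E,E'}=\frac{i^d\,e^{2\pi i((\nu|\beta')+(\nu'|\beta))}}{|D|^{1/2}\,|W_\mu|\,|W_{\mu'}|}
\sum_{w\in W}\epsilon(w)e^{-2\pi i(w\nu|\nu')/\kappa}\\
\times\sum_{y\in W}\epsilon(y)\,\langle yt_E,t_{E'}\rangle\,e^{-2\pi i\kappa(y\beta|\beta')}.
\end{multline*}
\end{MainTheorem}

For even $f$, the fusion rules follow by the Verlinde formula \cite{Hua}. In (a), the list of candidates comes from \cite{AvE}, where $H^0_f(L_k(\g))$ is also shown to be simple when $f$ has a good even grading. The transitivity on $X_\mu$ is due to Losev \cite{Los}, and the count is a case of the results of \cite{BL,DF}. The new assertions are the simplicity in general and parts (b) and (c).

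The numbers $\langle yt_E,t_{E'}\rangle$ are rational, and they are defined by an Euler form on the finite $\W$-algebra. In Sect.~\ref{sec:closed} we identify $t_E$ explicitly whenever $|X_\mu|\leq2$ or $W_\mu$ is a parabolic subgroup. In the remaining case we obtain a closed formula only for the sum of the $t_E$ over $X_\mu$.

The proof has three steps, which follow the preliminaries of Sects.~\ref{sec:adm} and \ref{sec:finite}. In Sect.~\ref{sec:BRST} we reduce $\affg$-modules whose graded pieces are Whittaker modules. This produces every simple module and expresses it through Verma modules. In Sect.~\ref{sec:traces} we interpolate the traces on their top components by polynomials. The theta series of these polynomials transform by a unitary matrix $S'$. In Sect.~\ref{sec:proof} we compare them with the functions $Z_E$ to leading order only, which shows that $S'^{-1}S$ is unipotent. Being also unitary, it is the identity.

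\section{Admissible weights}\label{sec:adm}

Weights are shifted by $\rho$. Thus $M(\xi)$ and $L(\xi)$ are the Verma and simple modules over $U=U(\g)$ of highest weight $\xi-\rho$, and the centre of $U$ is $\mathcal Z=\C[\h^*]^W$. Call $\xi$ \emph{regular dominant} if $(\xi|\alpha)>0$ for all $\alpha\in\Delta_\xi^+$. In that case the annihilator $J_\xi$ of $L(\xi)$ is the unique maximal ideal with central character $\xi$, its associated variety has dimension $|\Delta|-|\Delta_\xi|$, and
\begin{equation}\label{eq:Weyl}
[L(\xi)]=\sum_{w\in W_\xi}\epsilon(w)[M(w\xi)].
\end{equation}
See \cite{Jan} for these facts and for translation functors.

The lattice $\Gamma$ equals $pQ^\vee$ if $q$ is prime to the lacity, and $pQ$ otherwise. It is even for the form $(\ |\ )/\kappa$, and its dual is $\Gamma^*=P+\kappa P^\vee$. Let $\mu=\nu-\kappa\beta\in\Gamma^*$. The integral affine Weyl group $\widehat W(\mu)$ of $\mu+\kappa\Lambda_0$ is conjugate to that of $k\Lambda_0$ under the translation by $\beta$. It is isomorphic to $W\ltimes\Gamma$, and the finite parts of the orbit of $\mu+\kappa\Lambda_0$ form the set
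\[
O(\mu)=\{w\nu-\kappa\beta+\gamma : w\in W,\ \gamma\in\Gamma\}\subset\mu+Q .
\]
Call $\mu$ \emph{admissible} if $\mu\in Pr^k+\rho$. This means that $\mu\in\Gamma^*$ and that $\mu+\kappa\Lambda_0$ is positive on its positive integral real coroots \cite[Sect.~2]{AvE}. For any $\mu\in\Gamma^*$, either a reflection of $\widehat W(\mu)$ fixes $\mu$, or the orbit is free and $O(\mu)$ contains exactly one admissible weight. For admissible $\mu$ and $\xi=w\nu-\kappa\beta+\gamma$ we put $\epsilon(\xi)=\epsilon(w)$.

The group $W\times W$ acts on $D$ by
\[
(w,y)(\nu-\kappa\beta)=w\nu-\kappa y\beta .
\]
This is well defined because $w\zeta-\zeta\in\Gamma$ for $\zeta\in P\cap\kappa P^\vee$. It preserves $(\ |\ )/\kappa$ modulo $\Z$ because $(w\nu|y\beta)\equiv(\nu|\beta)$ modulo $\Z$.

\begin{Lemma}\label{lem:adm}
Let $\mu$ and $\mu'$ be admissible.

{\upshape(a)} If $\xi\in O(\mu)$ is regular dominant and $W$-conjugate to an admissible weight, then $\xi=\mu$.

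{\upshape(b)} The images of $\mu$ and $\mu'$ in $D$ lie in one $W\times W$-orbit if and only if $\mu'\in W\mu$. The stabilizer of the image of $\mu$ is $1\times W_\mu$.
\end{Lemma}

\begin{proof}
(a) The group $W$ permutes the roots $\alpha+n\delta$ with $n>0$, so $\xi+\kappa\Lambda_0$ is positive on the integral ones among them. It is also positive on $\Delta_\xi^+$. Hence $\xi$ is admissible, and $\xi=\mu$.

(b) The diagonal subgroup acts in the usual way, which gives one implication. Suppose that $(w,y)\mu=\mu'$ in $D$. Then $y\mu\in O(\mu')$. Choose $y'\in W_{\mu'}$ with $y'y\mu$ regular dominant. By (a), $y'y\mu=\mu'$.

If $\mu'=\mu$, then $y'y=1$, so $y\in W_\mu$. For $\alpha\in\Delta_\mu$ we have $(1,s_\alpha)\mu-\mu=\kappa(\alpha|\beta)\alpha^\vee\in\Gamma$. Thus $1\times W_\mu$ fixes the image of $\mu$. So does $(w,1)$, whence $w=1$.
\end{proof}

\section{Finite $\W$-algebras}\label{sec:finite}

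Let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the Dynkin grading, defined by an element $x_0$, with $f\in\g_{-1}$. Put $\n=\g_{>0}$. Let $\m$ be the sum of $\g_{\geq1}$ and a Lagrangian subspace of $\g_{1/2}$, and let $\chi$ be the character of $\m$ given by $f$. A $\g$-module $N$ is \emph{Whittaker} if all $x-\chi(x)$, $x\in\m$, act locally nilpotently. We write $\Wh(N)$ for their common kernel.

Put $\mathsf G=U\otimes_{U(\m)}\C_\chi$. The finite $\W$-algebra is $A=\Wh(\mathsf G)$. By Skryabin's theorem, $\Wh$ is an equivalence from Whittaker modules to $A$-modules, and its higher derived functors vanish on Whittaker modules \cite{GG}. The Kazhdan filtration $(A_n)_{n\in\frac12\Z_{\geq0}}$ gives $\g_j$ the degree $1-j$, and $\gr A$ is the ring of functions on the Slodowy slice $\mathscr S_f$. The algebra $A$ is free over its centre $\mathcal Z$. We write $U_\xi$ and $A_\xi$ for the central quotients.

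We use the following results of \cite{Los,Gin}; see also \cite[Sect.~4]{AvE}. The functor $X\mapsto X_\dagger=\Wh(X\otimes_U\mathsf G)$ from Harish-Chandra bimodules to $A$-bimodules is exact, and $\Wh(X\otimes_UN)=X_\dagger\otimes_A\Wh(N)$. If $\mu$ is regular dominant and the associated variety of $J_\mu$ lies in $\overline{\Orb}_q$, then
\begin{equation}\label{eq:Losev}
(U/J_\mu)_\dagger=\bigoplus_{E\in X_\mu}E\otimes E^* .
\end{equation}
Here $X_\mu$ is the set of simple $A$-modules whose Whittaker module is killed by $J_\mu$. It is empty unless $|\Delta_\mu^+|=d$, in which case it is one orbit of finite-dimensional modules under the component group. This applies to every admissible $\mu$ and to every regular dominant $\xi\in\mu+P$. Translation from $\mu$ to $\xi$ is an equivalence, and it induces a bijection
\[
X_\mu\to X_\xi,\qquad E\mapsto E_\xi .
\]

Put $\bar A=A/[A,A]$, and let $\bar A_n$ be the image of $A_n$.

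\begin{Lemma}\label{lem:v}
There is a semisimple $v\in\g^f\cap\g_0$ such that $\operatorname{ad}(x_0+v)$ has integer eigenvalues. Consequently $\bar A_{n+1/2}=\bar A_n$ for $n\in\Z$.
\end{Lemma}

\begin{proof}
The element $f$ is distinguished, hence even, in a Levi subalgebra containing $x_0$. Choose $v$ in its centre so that the remaining simple roots also take integer values on $x_0+v$. Viewed in $A$, the element $v$ acts by commutators on $\gr_nA$ with eigenvalues in $n+\Z$. These are nonzero if $n\notin\Z$.
\end{proof}

Let $Y$ be a finite-dimensional $\g$-module. The bimodule $(Y\otimes U)_\dagger=\Wh(Y\otimes\mathsf G)$ is free of rank $\dim Y$ as a right $A$-module. Grade $Y$ so that $\g_j$ acts with degree $-j$. The associated graded of this bimodule is then $Y\otimes\C[\mathscr S_f]$ \cite{Goo}. Taking the trace of the matrix of left multiplication defines a linear map $T_Y\colon\bar A\to\bar A$. If $E=\Wh(N)$ is finite-dimensional, then
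\begin{equation}\label{eq:TY}
\tr_{\Wh(Y\otimes N)}=\tr_E\circ\,T_Y .
\end{equation}
Let $\Omega\in\mathcal Z$ be the element $\xi\mapsto|\xi|^2$.

\begin{Lemma}\label{lem:TY}
For $n\in\Z$ and $a\in\bar A_n$ we have
\[
T_Ya-(\dim Y)a\in\bar A_{n-1},\qquad T_Y(\Omega a)-\Omega\,T_Ya\in\bar A_n .
\]
\end{Lemma}

\begin{proof}
An element $x\in\g_j$ acts on $Y\otimes\mathsf G$ by $1\otimes x+x\otimes1$, and the two terms have degrees $1-j$ and $-j$. So $a$ acts on $Y\otimes\C[\mathscr S_f]$ as multiplication by its symbol. With Lemma~\ref{lem:v} this gives the first claim.

The left and right actions of $\Omega$ differ by a scalar plus $2\sum_ix_i\otimes x^i$, where $(x_i)$ and $(x^i)$ are dual bases of $\g$. This operator has degree $1$. Its symbol at $s\in\mathscr S_f$ is the action of $2s$ on $Y$, which has trace zero. Hence $T_Y(\Omega a)-\Omega T_Ya\in\bar A_{n+1/2}=\bar A_n$.
\end{proof}

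\section{The BRST reduction of Whittaker modules}\label{sec:BRST}

The vertex algebra $\W^k$ is freely generated by fields indexed by a basis of $\g^f$ \cite{KW04}. Its Zhu algebra is $A$, and the conformal weight induces the Kazhdan filtration \cite{DK}. We write $[u]\in A$ for the class of $u\in\W^k$, and $\bM(E)$ for the Verma module with top $E$. It is spanned by the ordered monomials in the negative modes of the generators, applied to $E$. On a top component with central character $\xi$ one has \cite{KW08,AvE}
\begin{equation}\label{eq:L0}
L_0-\frac c{24}=\frac{|\xi|^2}{2\kappa}-\frac{\dim\g^f}{24}.
\end{equation}
The vertex algebra $\widetilde\W=H^0_f(L_k(\g))$ is a nonzero lisse quotient of $\W^k$ \cite{Ara15a}. By \cite[Sects.~3--4]{AvE}, its Zhu algebra is
\begin{equation}\label{eq:ZhuW}
\operatorname{Zhu}(\widetilde\W)=\prod_{\mu\in\Adm}(U/J_\mu)_\dagger .
\end{equation}

\subsection{The functor}
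Let $\Cx$ be the BRST complex of \cite{KRW}, whose cohomology is $\W^k$, and let $\dd$ be its differential. It is generated by the currents, the charged fermions $\varphi_a,\varphi^a$ attached to $\n$, and the neutral fields $\Phi_a$ attached to $\g_{1/2}$. In a Ramond twisted $\Cx$-module all modes have integer indices. The modes of the currents $x$ satisfy the relations of $\affg$ once $k(x_0|x)$ is subtracted from the zero modes. The zero modes generate the tensor product of $U$, a Clifford algebra and a Weyl algebra. For a $\g$-module $N$, this algebra acts on
\[
K(N)=\Hom_\C\big({\textstyle\bigwedge}\n\otimes(U(\n)\otimes_{U(\m)}\C_\chi),N\big),
\]
and $\dd$ acts as the Chevalley differential computing $\operatorname{Ext}_\m(\C_\chi,N)$. For Whittaker $N$ the cohomology is the $A$-module $\Wh(N)$, in degree $0$ \cite{GG,DK}.

Let $\mathsf{Wh}_k$ be the category of $\Z_{\geq0}$-graded $\affg$-modules $M=\bigoplus M_n$ of level $k$ such that each $M_n$ is Whittaker. Let $\mathcal F$ be the Fock space for the nonzero modes of $\varphi_a,\varphi^a,\Phi_a$. Then $\Cx(M)=\mathcal F\otimes\bigoplus_nK(M_n)$ is a $\Cx$-module, and its cohomology spaces $H^i(M)$ are $\W^k$-modules. This is the ``$-$'' reduction, applied outside category $\mathcal O$.

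Let $\affg_-$ and $\affg^f_-$ be the spans of the negative modes of $\g$ and $\g^f$.

\begin{Lemma}\label{lem:induced}
Let $K$ be any module over the zero modes, graded by charge. Let $\bI(K)=U(\affg_-)\otimes\mathcal F\otimes K$ be the induced $\Cx$-module. The ordered monomials in the negative modes of the generators of $\W^k$ give isomorphisms
\[
\Sym(\affg^f_-)\otimes H^i(K)\xrightarrow{\ \sim\ }H^i(\bI(K)).
\]
\end{Lemma}

\begin{proof}
We use the two $\dd$-stable subalgebras of \cite[Sect.~4]{KW04}. The subalgebra $\Cx^+$ is generated by the $\varphi_a$ and $\dd\varphi_a$. The subalgebra $\Cx^-$ is generated by the $\varphi^a$, the $\Phi_a$ and the modified currents $J^a$ with $a\in\g_{\leq0}$. The negative modes of these two sets of generators span Lie superalgebras $\mathfrak c^+$ and $\mathfrak c^-$.

The fields $\dd\varphi_a$ and $J^a$ equal the current $a$ plus terms containing no currents. Filtering by the number of currents therefore gives an isomorphism of complexes
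\[
\bI(K)\cong U(\mathfrak c^+)\otimes\bI^-,\qquad \bI^-=U(\mathfrak c^-)\otimes K,
\]
where $\bI^-$ is the $\Cx^-$-submodule generated by $K$. The complex $\mathfrak c^+$ is acyclic, so $H(\bI(K))=H(\bI^-)$.

Each generator $x$ of $\Cx^-$ has conformal weight $\Delta_x\geq\frac12$. Filter $\bI^-$ by giving all modes of $x$ the degree $\Delta_x-\frac14$, and $K$ the degree $0$. This filtration is finite on each graded component. Commutators lower it strictly, so $\gr\bI^-=\Sym(\mathfrak c^-)\otimes K$. The modes of an element of $\Cx^-$ of weight $\Delta>0$ have degree at most $\Delta-\frac14$. Only its part that is linear in the generators and free of derivatives contributes in that degree.

It follows that $\gr\dd$ is the sum of the differential of $K$ and the linear part of $\dd$. By the formulas of \cite{KW04}, this linear part is, mode by mode, the map
\[
\operatorname{ad}f\colon\g_{\leq1/2}\to\g_{<0}\cong\n^* .
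\]
It is surjective with kernel $\g^f$. Hence $H(\gr\bI^-)=\Sym(\affg^f_-)\otimes H(K)$.

Finally, the generator of $\W^k$ attached to $a\in\g^f$ is a cocycle in $\Cx^-$ with linear part $J^a$ \cite[Theorem~4.1]{KW04}. So the map in the statement comes from a filtered map of complexes whose associated graded is a quasi-isomorphism.
\end{proof}

For a $\g$-module $N$, let $\Ind N$ and $\Coind N$ be the induced and the graded coinduced $\affg$-modules of level $k$ with top $N$. Let $\widehat L(N)$ be the image of the natural map $\Ind N\to\Coind N$. The next proof follows the scheme that Arakawa used for highest weight modules \cite{Ara11}.

\begin{Theorem}\label{thm:exact}
On $\mathsf{Wh}_k$ we have $H^i=0$ for $i\neq0$, so $H^0$ is exact. If $N$ is Whittaker and $E=\Wh(N)$, then $H^0(\Ind N)=\bM(E)$. If $E$ is simple, then $H^0(\widehat L(N))=\bL(E)$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:induced}, $H(\Ind N)$ lies in degree $0$ and is freely spanned by the ordered monomials applied to $E$. So it is $\bM(E)$.

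Contragredient $\Cx$-modules are defined, since $L_1$ is locally nilpotent on $\Cx$. Up to scalars, transposition fixes $\dd$ and exchanges the modes $x_n$ and $x_{-n}$ of each generator for $n\neq0$. The contragredient of $\Cx(\Coind N)$ is therefore $\bI(K(N)^*)$. By Lemma~\ref{lem:induced}, $H(\Coind N)$ lies in degree $0$, and its contragredient is generated by its top. Thus every nonzero submodule of $H^0(\Coind N)$ meets the top.

Any $M\in\mathsf{Wh}_k$ is a quotient of the module $M'$ induced from $M$ over the nonnegative modes. The module $M'$ has a filtration, finite in each degree, whose quotients are shifts of the $\Ind M_n$. Hence $H^i(M)\cong H^{i+1}(\ker(M'\to M))$ for $i>0$. In a fixed graded component, the charge on $\Cx(M)$ is bounded independently of $M$. Iterating gives $H^i(M)=0$ for $i>0$. Embedding $M$ in a coinduced module gives the vanishing for $i<0$ in the same way.

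By exactness, $H^0(\widehat L(N))$ is the image of $\bM(E)$ in $H^0(\Coind N)$. This image is simple when $E$ is.
\end{proof}

\subsection{Simple modules}

\begin{Proposition}\label{prop:WK}
Let $\mu\in\Adm$ and $E\in X_\mu$. Let $O^+(\mu)$ be the set of regular dominant elements of $O(\mu)$. The composition factors of $\bM(E)$ are $\bL(E)$, once, and modules $\bL(E_\xi)$ with $\xi\in O^+(\mu)\setminus\{\mu\}$. Moreover, as an identity of composition multiplicities,
\begin{equation}\label{eq:WK}
[\bL(E)]=\sum_{\xi\in O^+(\mu)}\epsilon(\xi)\,[\bM(E_\xi)].
\end{equation}
\end{Proposition}

\begin{proof}
Let $\mathcal S$ be the category of finite direct sums of modules $L(\xi)$ with $\xi\in\mu+P$ regular dominant. By \eqref{eq:Weyl}, the class of $Y\otimes L(\xi)$ is a combination of classes of such modules. They have no extensions in category $\mathcal O$, because a dominant Verma module is projective and its radical has no dominant composition factor. So $\mathcal S$ is stable under tensoring with finite-dimensional modules.

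Let $N$ be the Whittaker module of $E$. For $X\in\mathcal S$ put
\[
\Psi(X)=\mathcal L(M(\mu),X)\otimes_UN,
\]
where $\mathcal L$ denotes the $\operatorname{ad}\g$-finite linear maps. The functor $\Psi$ is exact, since $\mathcal S$ is semisimple. It commutes with tensoring by $Y$ and with the action of $\mathcal Z$, hence with translation. As $\mathcal L(M(\mu),L(\mu))=U/J_\mu$ \cite{BG,Jan}, we have $\Psi(L(\mu))=N$. Therefore $\Wh(\Psi(L(\xi)))=E_\xi$.

Apply $\Psi$ degree by degree to graded $\affg$-modules with components in $\mathcal S$, letting $\affg$ act on linear maps by composition. This is an exact functor to $\mathsf{Wh}_k$. It commutes with $\Ind$ and $\Coind$, hence with $\widehat L$. By Theorem~\ref{thm:exact}, the exact functor $H^0\circ\Psi$ sends $\Ind L(\xi)$ to $\bM(E_\xi)$ and $\widehat L(L(\xi))$ to $\bL(E_\xi)$.

It remains to check the two assertions for $\affg$. The first is the linkage principle. The second is the Kac--Wakimoto character formula \cite{KW88}, which writes $[\widehat L(L(\mu))]$ as the alternating sum of the Verma modules over $O(\mu)$. Grouping its terms by $W_\mu$-orbits and using \eqref{eq:Weyl} gives $\sum_{\xi\in O^+(\mu)}\epsilon(\xi)[\Ind L(\xi)]$.
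\end{proof}

\begin{Corollary}\label{cor:simple}
The vertex algebra $\widetilde\W$ is simple.
\end{Corollary}

\begin{proof}
By Lemma~\ref{lem:adm}(a) and \eqref{eq:ZhuW}, $\bL(E_\xi)$ is not a $\widetilde\W$-module for $\xi\in O^+(\mu)\setminus\{\mu\}$. So $\bL(E)$ is the only nonzero quotient of $\bM(E)$ that is a $\widetilde\W$-module. Since \eqref{eq:ZhuW} is semisimple, every $\widetilde\W$-module generated by its top is semisimple.

Twist the vacuum module of $\widetilde\W$ by the current $v$ of Lemma~\ref{lem:v}, as in \cite{Li}. The result $M$ is Ramond twisted, and its submodules are the ideals of $\widetilde\W$. Its grading is $L_0+v_0$ up to a constant. Since $\widetilde\W$ is lisse, the spanning set of \cite{GN} shows that the eigenvalues of $v_0$ in weight $n$ are $O(\sqrt n)$. So $M$ has positive energy and finite-dimensional components.

Let $M'$ be the submodule generated by the top, and $M''$ the largest submodule that does not meet the top. The module $M'$ is semisimple, so $M'\cap M''=0$. The contragredient of $M/M''$ is generated by its top, hence is semisimple. So $M/M''$ is generated by its top, and $M=M'\oplus M''$. But $\widetilde\W$ has a unique maximal ideal, as its weight zero space is $\C$. Hence $M''=0$ and $M'$ is simple.
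\end{proof}

\section{Coherent traces and the Euler form}\label{sec:traces}

A \emph{coherent trace} is a linear map $t\colon\bar A\to\C[\h^*]$ such that
\[
t(za)=z\,t(a),\qquad t(T_Ya)(\xi)=\sum_{\lambda}\dim Y_\lambda\;t(a)(\xi+\lambda)
\]
for all $z\in\mathcal Z$ and all finite-dimensional $Y$. Evaluation at $\xi$ gives a trace $t_\xi$ on $A_\xi$. The group $W$ acts on coherent traces by $(wt)_\xi=t_{w^{-1}\xi}$.

\begin{Lemma}\label{lem:tE}
Let $\mu$ be admissible and $E\in X_\mu$. There is a unique coherent trace $t_E$ with $(t_E)_\xi=\tr_{E_\xi}$ for all regular dominant $\xi\in\mu+P$. It satisfies $wt_E=\epsilon(w)t_E$ for $w\in W_\mu$.
\end{Lemma}

\begin{proof}
Extend $\xi\mapsto\tr_{E_\xi}(a)$ to a $W_\mu$-anti-invariant function $t(a)$ on $\mu+P$. The classes $\sum_{w\in W_\mu}\epsilon(w)[M(w\xi)]$ form a coherent family in $K_0(\mathcal S)$. Applying $\Wh\circ\Psi$ and \eqref{eq:TY} shows that $t$ satisfies the two identities on $\mu+P$.

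Let $\C[P]$ act on functions by translations. By Lemma~\ref{lem:TY}, a power of the augmentation ideal of $\C[P]^W$ kills $t(a)$. The only zero of this ideal in $\operatorname{Spec}\C[P]$ is the identity. So a power of the augmentation ideal of $\C[P]$ kills $t(a)$, and $t(a)$ is a polynomial. The rest follows by Zariski density.
\end{proof}

Let $\xi$ be regular dominant, and let $X$ be a Harish-Chandra bimodule with right central character $\xi$. By \cite{BG}, $X\mapsto X\otimes_UM(\xi)$ is an equivalence onto the part of category $\mathcal O$ with weights in $\xi+P$, and the projective objects are the summands of the $Y\otimes U_\xi$. Thus $X_\dagger$ has a finite resolution by bimodules that are finitely generated and projective as right $A_\xi$-modules. For $a\in A$, take the alternating sum of the Hattori--Stallings traces of $a$ on this resolution. Applying a trace $s$ on $A_\xi$ to it defines a trace $X\cdot s$ on $A$.

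\begin{Lemma}\label{lem:transfer}
If $[X\otimes_UM(\xi)]=\sum_\zeta m_\zeta[M(\zeta)]$, then $X\cdot t_\xi=\sum_\zeta m_\zeta t_\zeta$ for every coherent trace $t$. In particular $t_\xi$ determines $t$.
\end{Lemma}

\begin{proof}
The formula holds for $X=U_\xi$. It passes from $X$ to $Y\otimes X$ because $(Y\otimes X)\cdot s=(X\cdot s)\circ T_Y$. It passes to the generalized eigenspaces of the left action of $\mathcal Z$, because the projections onto them are given by elements of $\mathcal Z$. These operations include translation and wall-crossing, so the bimodules they produce span the Grothendieck group. Both sides are additive, which proves the formula. It shows that $t_\xi$ determines $t_\zeta$ for all $\zeta$ in the Zariski dense set $\xi+P$.
\end{proof}

\begin{Proposition}\label{prop:Euler}
There is a $W$-invariant bilinear form $\langle\ ,\ \rangle$ on coherent traces such that, for every admissible $\mu$ and every coherent trace $t$,
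\begin{equation}\label{eq:proj}
\sum_{w\in W_\mu}\epsilon(w)\,wt=\sum_{E\in X_\mu}\langle t_E,t\rangle\,t_E .
\end{equation}
\end{Proposition}

\begin{proof}
Put $A^e=A\otimes_{\mathcal Z}A^{\mathrm{op}}$, a Noetherian ring. Over an algebraic closure of the fraction field of $\mathcal Z$, it becomes a regular central quotient of a finite $\W$-algebra of $\g\oplus\g$. Such a quotient has finite global dimension by the localization theorem \cite{Gin}. So there is a nonzero $z\in\mathcal Z$ such that $A[z^{-1}]$ has a finite resolution by finitely generated projective $A^e[z^{-1}]$-modules. Write its class as $[e]-n$, with $e$ an idempotent matrix and $n\in\Z$, and write $\tr e-n=z^{-r}\sum_ja_j\otimes b_j$. Define
\begin{equation}\label{eq:form}
\langle t,t'\rangle_\xi=z(\xi)^{-r}\sum_jt_\xi(a_j)\,t'_\xi(b_j).
\end{equation}

Since $A$ is flat over $\mathcal Z$, the resolution specializes whenever $z(\xi)\neq0$. Thus \eqref{eq:form} is the value of $t_\xi\otimes t'_\xi$ on the Hattori--Stallings class of the diagonal bimodule $A_\xi$. This description is Morita invariant. For $\lambda\in P$ and very general $\xi$, translation is a Morita equivalence from $A_\xi$ to $A_{\xi+\lambda}$. It sends $t_\xi$ to $t_{\xi+\lambda}$ by Lemma~\ref{lem:transfer}. So the rational function \eqref{eq:form} of $\xi$ is $P$-periodic, hence constant. Its value $\langle t,t'\rangle$ is $W$-invariant because $\langle wt,wt'\rangle_\xi=\langle t,t'\rangle_{w^{-1}\xi}$.

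Now choose a regular dominant $\xi\in\mu+P$ with $z(\xi)\neq0$, and compute $(U/J_\xi)\cdot t_\xi$ in two ways. By \eqref{eq:Weyl} and Lemma~\ref{lem:transfer}, it is $\sum_{w\in W_\mu}\epsilon(w)t_{w\xi}$. By \eqref{eq:Losev}, it is $\sum_Et_\xi([E_\xi^*])\tr_{E_\xi}$, where $[E^*_\xi]$ is the Hattori--Stallings class of the right module $E_\xi^*$. Tensoring the resolution of the diagonal with $E_\xi^*$ shows that $t_\xi([E_\xi^*])=\langle t_E,t\rangle$. So \eqref{eq:proj} holds at $\xi$, and therefore everywhere.
\end{proof}

The next proof adapts Zalesskii's argument on traces of idempotents \cite{Zal}.

\begin{Lemma}\label{lem:rational}
Let $E\in X_\mu$ and $E'\in X_{\mu'}$ with $\mu,\mu'\in\Adm$, and let $w\in W$. Then $b=\langle wt_E,t_{E'}\rangle$ is rational.
\end{Lemma}

\begin{proof}
Fix a regular dominant $\xi'\in\mu'+P$ with $z(\xi')\neq0$. Choose a finitely generated subring $R\subset\C$ in which $q$ and $z(\xi')$ are invertible, and over which the following are defined: the algebras $A$ and $\mathcal Z$; the elements $z,e,a_j,b_j$; the polynomials $t_E(a_j)$; the modules $E$ and $E'_{\xi'}$; and the bimodules $(Y\otimes U)_\dagger$ for the fundamental representations $Y$. Then $b\in R$.

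Let $\mathfrak p$ be a maximal ideal of $R$, of residue characteristic $l$. Let $\mathfrak o\supset R$ be a valuation ring of $\C$ centred at $\mathfrak p$. Since $\Gamma^*\subset\frac1qP$ and $l\nmid q$, there is a regular dominant $\xi\in\mu+P$ with $\xi-w^{-1}\xi'\in\frac lqP$. The module $E_\xi$ is a summand of an iterated tensor product of the above bimodules with $E$. Intersecting it with the $\mathfrak o$-form of that product gives an $\mathfrak o$-form of $E_\xi$.

The reductions of $E_\xi$ and $E'_{\xi'}$ have the same central character. So $A^e[z^{-1}]$ acts on the reduction of $E_\xi\otimes(E'_{\xi'})^*$. By \eqref{eq:form} at $\xi'$, the trace of $\tr e-n$ on this module is the reduction of $b$. Since $e$ is idempotent, this trace lies in $\mathbb F_l$.

Thus $b$ lies in the prime field modulo every maximal ideal of $R$. The same then holds for all closed points in a dense open subset of $\operatorname{Spec}\Z[b]$. This is impossible if $b$ is transcendental, and for algebraic $b$ it forces $b\in\Q$ by Chebotarev's theorem.
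\end{proof}

Let $\T_\Q$ be the $\Q$-span of all the $wt_E$, and put $\T=\T_\Q\otimes_\Q\R$. A \emph{sign vector} for $\mu$ is a vector on which $W_\mu$ acts by $\epsilon$.

\begin{Corollary}\label{cor:basis}
For admissible $\mu$, the $t_E$ with $E\in X_\mu$ form a basis of the sign vectors for $\mu$ in $\T$, and $\langle t_E,t_{E'}\rangle=|W_\mu|\delta_{E,E'}$. The form $\langle\ ,\ \rangle$ is an inner product on $\T$, and $\T\otimes\C$ embeds in the space of coherent traces.
\end{Corollary}

\begin{proof}
The $t_E$ with $E\in X_\mu$ are linearly independent, so the first sentence follows from \eqref{eq:proj} and Lemma~\ref{lem:rational}. Since $\T$ is generated by sign vectors, each of its irreducible constituents has a nonzero sign vector for some $\mu$. On an isotypic component, the form is the tensor product of an inner product with a form on the multiplicity space. Restricting to sign vectors shows that the latter is an inner product too. Likewise, the kernel of the map to coherent traces is a submodule without sign vectors, so it is zero.
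\end{proof}

The link with Springer theory is the following result of Etingof--Schedler \cite{ES} and Dhillon--F{\ae}rgeman \cite[Sect.~6]{DF}. For regular dominant $\xi$, the space of traces on $A_\xi$ is isomorphic to $H_{2d}(\B_f,\C)$, and the Grothendieck ring $\Z[W_\xi]$ of the principal block of Harish-Chandra $U_\xi$-bimodules acts on it by the Springer action.

\begin{Proposition}\label{prop:Springer}
There is an isometric $W$-embedding $\T\hookrightarrow H_{2d}(\B_f,\R)$. Any such embedding contains in its image all sign vectors for all $\mu\in\Adm$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:transfer}, $t\mapsto t_\rho$ is an injective $W$-map from $\T\otimes\C$ to the traces on $A_\rho$. So the multiplicities in $\T$ are at most those in $H_{2d}(\B_f,\R)$, which gives an isometric embedding.

The bimodule $U/J_\mu$ has class $\sum_{w\in W_\mu}\epsilon(w)w$. By \eqref{eq:Losev}, it sends every trace on $A_\mu$ into the span of the $\tr_E$, $E\in X_\mu$. So the sign vectors for $\mu$ in $H_{2d}(\B_f,\R)$ span a space of dimension at most $|X_\mu|$. In $\T$ they span a space of exactly this dimension.
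\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Part (a) follows from \eqref{eq:Losev}, \eqref{eq:ZhuW}, Corollaries~\ref{cor:simple} and \ref{cor:basis}, and Proposition~\ref{prop:Springer}. So do the assertions of (c) about the vectors $t_E$. It remains to prove the two formulas. Put $I=\bigsqcup_{\mu\in\Adm}X_\mu$.

\begin{Lemma}\label{lem:unitary}
The matrix $S$ is unitary.
\end{Lemma}

\begin{proof}
A matrix satisfying \eqref{eq:Zhu} exists by \cite[Main Theorem~1]{AvE}. The integer weight part $V$ of $\W_k$ is strongly rational by \cite[Main Theorem~4 and its proof]{McR}. The $S$-matrix of $V$ is therefore unitary \cite{Hua,DLN}, and we are done if $V=\W_k$.

Otherwise $V$ is the fixed subalgebra of the involution $e^{2\pi iv_0}$, which acts on every simple module. So each $\bL(E)$ is a sum of two simple $V$-modules, and all these summands are pairwise non-isomorphic \cite{MT}. Hence $S$ is the matrix of a unitary operator on an invariant subspace, in an orthogonal basis of vectors of equal length.
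\end{proof}

Each $a\in\bar A$ defines a $W$-map $F_a\colon\T\to\C[\h^*]$, $t\mapsto t(a)$. For $n\in\Z$ let $\Pol_n=\{F_a:a\in\bar A_n\}$, a finite-dimensional space. Let $\nabla^2$ be the Laplacian on $\h^*$, and let $\ell=\dim\h$.

\begin{Lemma}\label{lem:Laplace}
We have $\nabla^2\Pol_n\subset\Pol_{n-1}$, and $\Pol_n$ is spanned by maps whose values are homogeneous of a single degree.
\end{Lemma}

\begin{proof}
Translations by $P$ realize every constant coefficient operator on polynomials of bounded degree. Averaging over $W$, we find a complex combination $Y$ of finite-dimensional modules, of total dimension $0$, such that $T_Y$ acts on $\Pol_{n+2}$ as $\nabla^2$. By Lemma~\ref{lem:TY}, $\nabla^2\Pol_n\subset\Pol_{n-1}$, and $[\nabla^2,|\xi|^2]$ preserves $\Pol_n$. This commutator is $2\ell$ plus four times the Euler operator.
\end{proof}

For $x\in D$ and a polynomial $\phi$, put $\theta_x(\phi)=\sum_{\xi\in x+\Gamma}\phi(\xi)e^{\pi i\tau|\xi|^2/\kappa}$. For $F\in\Pol_n$ define a vector $\Theta(F)$ indexed by $I$:
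\[
\Theta_E(F)=\frac1{|W_\mu|\,\eta^{\dim\g^f}}\sum_{w\in W}\epsilon(w)\,\theta_{(w,1)\mu}(F(t_E)),\qquad E\in X_\mu .
\]
Let $S'$ be the matrix on the right-hand side of the formula in (c).

\begin{Lemma}\label{lem:theta}
The matrix $S'$ is unitary. If $F$ is homogeneous of degree $m$, then
\begin{equation}\label{eq:theta}
\Theta(F)(-1/\tau)=\tau^{m-d}\,S'\,\Theta\big(e^{\kappa\nabla^2/(4\pi i\tau)}F\big)(\tau).
\end{equation}
\end{Lemma}

\begin{proof}
Consider the Hilbert space $\C[D]\otimes\T$, the basis $(e_x)$ of $\C[D]$ being orthonormal. The group $W\times W$ acts unitarily by
\[
(w,y)(e_x\otimes t)=\epsilon(wy)\,e_{(w,y)x}\otimes yt .
\]
An orbit in $D$ containing no admissible weight supports no invariant vector, because its points are fixed by elements $(s,1)$ with $s$ a reflection. By Lemma~\ref{lem:adm}(b) and Corollary~\ref{cor:basis}, the invariants therefore have the orthogonal basis
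\[
v_E=\frac1{|W_\mu|}\sum_{w,y\in W}\epsilon(wy)\,e_{(w,y)\mu}\otimes yt_E,\qquad E\in I,
\]
and every $v_E$ has length $|W|$. The unitary operator
\[
e_x\otimes t\mapsto i^d|D|^{-1/2}\sum_{x'\in D}e^{-2\pi i(x|x')/\kappa}\,e_{x'}\otimes t
\]
commutes with $W\times W$, so it preserves the invariants. Taking inner products shows that it sends $v_E$ to $\sum_{E'}S'_{E,E'}v_{E'}$. Thus $S'$ is unitary.

For $\phi$ homogeneous of degree $m$, Poisson summation gives
\[
\theta_x(\phi)(-1/\tau)=\frac{(-i\tau)^{\ell/2}\tau^m}{|D|^{1/2}}\sum_{x'\in D}e^{-2\pi i(x|x')/\kappa}\,\theta_{x'}\big(e^{\kappa\nabla^2/(4\pi i\tau)}\phi\big)(\tau).
\]
The linear map $e_x\otimes t\mapsto\theta_x(F(t))$ is invariant under the diagonal copy of $W$, so it sends $v_E$ to $|W|\,\eta^{\dim\g^f}\Theta_E(F)$. Since $\dim\g^f=\ell+2d$ and $\eta(-1/\tau)=(-i\tau)^{1/2}\eta(\tau)$, we obtain \eqref{eq:theta}.
\end{proof}

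Let $\mathbb K$ be the field of meromorphic functions on the upper half-plane. Let $\V_n\subset\mathbb K^I$ be the $\mathbb K$-span of the $\Theta(F)$ with $F\in\Pol_n$. Write $Z(u)=(Z_E(u,\tau))_{E\in I}$.

\begin{Lemma}\label{lem:leading}
Let $n\in\Z$, and let $u\in\W^k$ be a sum of vectors of weights at most $n$. Then $Z(u)\equiv\Theta(F_{[u]})$ modulo $\V_{n-1}$. Moreover $\V_n=\mathbb K^I$ for large $n$.
\end{Lemma}

\begin{proof}
For any $A$-module $E$ we have $\bM(E)=\bigoplus_b b\,E$, where $b$ runs over the ordered monomials. For $x\in E$, straightening gives $u_0\,b\,x=\sum_{b'}b'a_{b'b}x$, with $a_{b'b}\in A$ independent of $E$ and $x$.

Give each mode of a generator the conformal weight of that generator as its degree. Commutators lower the degree. Modulo terms of lower degree, the modes therefore commute and the positive modes act by zero. So only products of zero modes contribute to $u_0$ in degree $n$. Hence $a_{bb}\equiv[u]$ modulo $A_{n-1/2}$.

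Let $(c_j)$ be a basis of $\bar A_{n-1}$. By Lemma~\ref{lem:v} and \eqref{eq:L0}, the trace function of $u$ on $\bM(E_\xi)$ is
\[
\eta^{-\dim\g^f}e^{\pi i\tau|\xi|^2/\kappa}\Big(t_E([u])(\xi)+\sum_jg_j\,t_E(c_j)(\xi)\Big),
\]
where the $g_j$ are formal power series in $e^{2\pi i\tau}$ independent of $E$ and $\xi$. Now \eqref{eq:WK} gives
\[
Z(u)=\Theta(F_{[u]})+\sum_jg_j\Theta(F_{c_j})
\]
as formal series. The entries of $Z(u)$ and of the vectors $\Theta(F)$ converge, and membership in a span is detected by minors. So the congruence holds over $\mathbb K$.

The leading coefficient of $\Theta_E(F_a)$ is $\tr_E(a)$, and the traces $\tr_E$ with $E\in I$ are linearly independent. This proves the last claim.
\end{proof}

\begin{proof}[End of the proof of the Main Theorem]
Write $\sharp$ for the substitution $\tau\mapsto-1/\tau$. By Lemma~\ref{lem:leading} and induction, $\V_n$ is spanned by the $Z(u)$ with $u$ of integer weight at most $n$. So \eqref{eq:Zhu} gives $\V_n^\sharp=S\V_n$. Lemmas~\ref{lem:Laplace} and \ref{lem:theta} give $\V_n^\sharp=S'\V_n$. Hence the constant matrix $R=S'^{-1}S$ preserves every $\V_n$.

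Let $F\in\Pol_n$ be homogeneous of degree $m$. Choose $u$ of $L_{[0]}$-weight $n$ with $F_{[u]}\equiv F$ modulo $\Pol_{n-1}$. Then $Z(u)^\sharp\equiv\Theta(F)^\sharp$ modulo $S'\V_{n-1}$. By \eqref{eq:Zhu} and \eqref{eq:theta},
\[
R\,\Theta(F)\equiv\tau^{m-d-n}\,\Theta(F)\pmod{\V_{n-1}} .
\]
If $\Theta(F)\notin\V_{n-1}$, then $\tau^{m-d-n}$ is an eigenvalue of a constant matrix, so $m=n+d$. Thus $R$ acts as the identity on each $\V_n/\V_{n-1}$, and it is unipotent. It is also unitary, by Lemmas~\ref{lem:unitary} and \ref{lem:theta}. Therefore $R=1$, which proves (c).

Finally take $n=0$. By Lemma~\ref{lem:Laplace}, $F_1$ is homogeneous. By Lemma~\ref{lem:leading}, $\Theta(F_1)=Z(|0\rangle)\neq0$. The argument above then shows that $F_1$ has degree $d$. The polynomial $t_E(1)$ is $W_\mu$-anti-invariant, hence divisible by $\Pi_\mu$, which also has degree $d$. So
\begin{equation}\label{eq:dim}
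t_E(1)=\frac{\dim E}{\Pi_\mu(\mu)}\,\Pi_\mu ,
\end{equation}
and (b) follows.
\end{proof}

\section{Action of the component group and closed formulas}\label{sec:closed}

The component group acts on $\bar A$, compatibly with $\mathcal Z$ and the operators $T_Y$ \cite{Los}. It therefore acts on $\T$, commuting with $W$ and permuting the $t_E$. Let $\bar t_\mu$ be the average of the $t_E$ over $X_\mu$. Let $\rho_\mu$ be the half-sum of $\Delta_\mu^+$. We use the inner product $(\phi,\psi)=(\phi(\partial)\psi)(0)$ on real polynomials. The Weyl denominator formula gives $(\Pi_\mu,\Pi_\mu)=|W_\mu|\,\Pi_\mu(\rho_\mu)$.

\begin{Proposition}\label{prop:average}
For $\mu,\mu'\in\Adm$, $y\in W$ and $E\in X_\mu$,
\[
\langle y\bar t_\mu,\bar t_{\mu'}\rangle=\frac{(y\Pi_\mu,\Pi_{\mu'})}{\sqrt{|X_\mu||X_{\mu'}|\,\Pi_\mu(\rho_\mu)\Pi_{\mu'}(\rho_{\mu'})}},
\qquad
\dim E=\frac{C\,\Pi_\mu(\mu)}{\sqrt{|X_\mu|\,\Pi_\mu(\rho_\mu)}},
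\]
where $C>0$ is independent of $\mu$ and $E$. For even $f$ we have $C^{-2}=\prod_\alpha(\alpha|\rho_0)$, where $\alpha$ runs over the positive roots of $\g_0$ and $\rho_0$ is their half-sum.
\end{Proposition}

\begin{proof}
The invariants of the component group in $\T$ are generated by the $\bar t_\mu$, and the sign vectors for $\mu$ among them are the multiples of $\bar t_\mu$. Since $\bar t_\mu(1)\neq0$, the map $t\mapsto t(1)$ is injective on the invariants, as in Corollary~\ref{cor:basis}.

Each $\Pi_\mu$ is proportional to the Goldie rank polynomial of $J_\mu$. It therefore generates the irreducible representation that the Springer correspondence attaches to $\Orb_q$ \cite{Jos}. So the invariants are irreducible, and on them $(t(1),t'(1))=C^2\langle t,t'\rangle$ for some $C>0$. Both formulas now follow from \eqref{eq:dim} and $\langle\bar t_\mu,\bar t_\mu\rangle=|W_\mu|/|X_\mu|$.

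For even $f$, the vacuum module has a one-dimensional top with central character $\rho-\kappa x_0$ \cite[Sect.~7]{AvE}. It is fixed by the component group, and its integral roots are those of $\g_0$. This gives $C$.
\end{proof}

If $|X_\mu|=1$, then $t_E=\bar t_\mu$. If $|X_\mu|=2$, the two vectors are $\bar t_\mu\pm u_\mu$, where $u_\mu$ is a sign vector for $\mu$ in $H_{2d}(\B_f,\R)$, orthogonal to $\bar t_\mu$ and of squared length $|W_\mu|/2$. This determines $u_\mu$ up to sign. The next result applies to orbits of any size.

\begin{Proposition}\label{prop:parabolic}
Choose $\Adm$ so that each $W_\mu$ that is parabolic is standard parabolic, and let $\B\to\B^\mu$ be the corresponding projection of flag varieties. The embedding of Proposition~\ref{prop:Springer} can be chosen so that, for all these $\mu$, the $t_E$ with $E\in X_\mu$ are the classes of the fibres of $\B\to\B^\mu$ contained in $\B_f$.
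\end{Proposition}

\begin{proof}
The weights $\xi\in(\mu+P)\cap(\rho+\Delta_\mu^\perp)$ are regular dominant and Zariski dense in $\rho+\Delta_\mu^\perp$. By \eqref{eq:dim}, $\dim E_\xi$ is constant on them. Traces of representations of a given dimension are characterized by polynomial identities \cite{Pro}. Hence $(t_E)_\rho$ is the trace of a finite-dimensional $A_\rho$-module.

So $t\mapsto t_\rho$ embeds the $W$-span of these $t_E$ in the real Grothendieck group of finite-dimensional $A_\rho$-modules. By its construction and Morita invariance, $\langle\ ,\ \rangle$ restricts to the usual Euler form there. The characteristic cycle map from this group to $H_{2d}(\B_f,\R)$ is $W$-equivariant \cite{Dod}. By localization and Riemann--Roch, it takes the Euler form to $(-1)^d$ times the intersection form.

The fibres in the statement form a basis of the sign vectors for $\mu$ \cite{BM}. They are disjoint smooth Lagrangians of Euler characteristic $|W_\mu|$, so they are orthogonal of squared length $|W_\mu|$. The cycle of $t_E$ is an effective integral combination of them with the same length. It is therefore one of them. Finally, an isometric $W$-embedding of a submodule of $\T$ extends to $\T$, by comparing multiplicities in the orthogonal complements.
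\end{proof}

\begin{Remark}
We expect that $t_E$ can always be taken to be the characteristic cycle of $E$. We have not proved this, and the Main Theorem does not depend on it.
\end{Remark}

\begin{Example}
Let $\g=\mathfrak{sp}_4$ and $q\in\{3,4\}$, as in \cite{Fas}. Then $d=1$ and $\Delta_\mu^+=\{\alpha\}$. The Springer representation is the sum of the reflection representation and the character $\epsilon_L$, which equals $-1$ on reflections in long roots and $1$ on the other reflections. So $\mu$ carries one module if $\alpha$ is short. If $\alpha$ is long, it carries two modules $E_\pm$, exchanged by the component group. For $q=3$ there are $(p-1)(p-2)/2$ weights of each kind, which gives the three families of \cite{Fas}. The $S$-matrix is obtained by substituting in (c)
\[
\langle yt_E,t_{E'}\rangle=
\begin{cases}
2(y\alpha|\alpha')&\text{if $\alpha,\alpha'$ are short},\\
(y\alpha|\alpha')&\text{if $\alpha,\alpha'$ have different lengths},\\
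\frac12(y\alpha|\alpha')+ss'\epsilon_L(y)&\text{if $\alpha,\alpha'$ are long, $E=E_s$, $E'=E'_{s'}$}.
\end{cases}
\]
At $k=-5/3$ there are nine simple modules, and the vacuum entry of $S$ is $1/\sqrt{12}$.
\end{Example}

\end{document}
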